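\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathrsfs,amsmath,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sW}{\mathscr W}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sZ}{\mathscr Z}
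\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\RZ}{RZ}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Fano hypersurfaces over arithmetic function fields]{The Kato--Kuzumaki conjecture for Fano hypersurfaces over arithmetic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a function field in $d$ variables over a $p$-adic field or over a number field, in which $-1$ is a sum of squares. We prove that $F$ has the property $C_1^{d+1}$ conjectured by Kato and Kuzumaki, and even its strong form: the Euler characteristic of any coherent sheaf on a proper $F$-scheme $X$ kills the quotient of the Milnor group $K_{d+1}(F)$ by the norms from the closed points of $X$. The degree $d+1$ is optimal. For $d=0$ and Fano hypersurfaces, this is a theorem of Wittenberg.
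\end{abstract}

\maketitle

\section{Introduction}

In 1986, Kato and Kuzumaki \cite{KK} proposed a Diophantine description of the cohomological dimension of a field. This article deals with the part of their conjecture that concerns Fano hypersurfaces.

We begin with the statement. If $X$ is a scheme of finite type over a field $F$, write $N_q(X/F)$ for the subgroup of the Milnor group $K_q(F)$ generated by the norms from the residue fields of the closed points of $X$. The field $F$ is \emph{$C_i^q$} if $N_q(X/F')=K_q(F')$ whenever $F'/F$ is finite and $X\subset\bP^n_{F'}$ is a hypersurface whose degree $m$ satisfies $m^i\leq n$. In characteristic $0$, the conjecture predicts that $F$ is $C_i^q$ exactly when $\cd(F)\leq i+q$. For $i=0$ this follows from the norm residue theorem \cite{Voe}. The conjecture fails for some very large fields \cite{Mer,CTM}, so the question is whether it holds for the fields that occur in arithmetic and geometry.

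Wittenberg \cite{Wit} proved that $p$-adic fields and totally imaginary number fields are $C_1^1$. To do so he introduced the following notion, inspired by \cite{ELW}.

\begin{definition*}
A field $F$ is \emph{strongly $C_1^q$} if $\chi(X,E)$ kills $K_q(F')/N_q(X/F')$ whenever $F'/F$ is finite, $X$ is a proper $F'$-scheme and $E$ is a coherent sheaf on $X$.
\end{definition*}

This implies $C_1^q$, since a hypersurface of degree $\leq n$ in $\bP^n$ has $\chi(\sO)=1$. Gambardella and Kartas \cite{GK} recently showed that $\Q_p$ is strongly $C_1^1$ and that $\Q_p((t_1))\cdots((t_n))$ is $C_1^{n+1}$. Izquierdo \cite{Izq} proved the conjecture for function fields of complex varieties. Function fields with arithmetic constants have proved harder. Izquierdo and Lucchini Arteche \cite{ILA2} showed that the function field of a $p$-adic curve is $C_2^2$, and obtained the bound predicted by $C_1^2$ when the curve has a point over the maximal unramified extension; see also \cite{Gam}. For function fields over number fields there are partial results in \cite{GS}, where it is noted that no property $C_i^q$ with $i>0$ was known for $k(t)$. The analogue of $C_1^q$ for homogeneous spaces is established in \cite{ILA1}.

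Our purpose is to settle the case $i=1$ of the conjecture for all these function fields. \emph{Let $F$ be a finitely generated extension of transcendence degree $d$ of a $p$-adic field or of a number field, and assume that $F$ is non-real. Then $F$ is strongly $C_1^{d+1}$} (Theorems \ref{th:padic} and \ref{th:global}). Such a field has cohomological dimension $d+2$ and is not $C_1^d$. We assume nothing about $d$, about reduction or about resolution of singularities, and the $p$-primary part is included. The properties $C_i^q$ with $q\leq d$ are not treated.

The proof fixes a prime $\ell$ not dividing $\chi(X,\sO_X)$ and a non-zero character of $K_{d+1}(F)/\ell$ that vanishes on the norms from $X$. We show that this character survives in an algebraic extension of $F$ whose absolute Galois group is a free pro-$\ell$ group. Freeness allows us to twist de Jong's Galois alterations, which then serve as a substitute for resolution of singularities. It follows that $X$ acquires a smooth model with geometrically integral closed fibre at every valuation. What remains is to pass from local to global. For $\ell\neq p$, and over number fields, we use the cohomological Hasse principles of Kerz--Saito \cite{KS} and Jannsen \cite{Jan}. These do not cover $\ell=p$. In that case we make the extension deeply ramified, obtain local points, and glue them with the help of Suslin's moving lemma and Berkovich curves.

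The text is organised as follows. In \S\ref{sec:towers} we reduce to one prime at a time and construct the algebraic extension. The local theorem is in \S\ref{sec:local}, and the two descent theorems are in \S\ref{sec:kato} and \S\ref{sec:cube}. We conclude over $p$-adic fields in \S\ref{sec:padic} and over number fields in \S\ref{sec:global}. Some consequences are collected in \S\ref{sec:rem}.

\medskip
\emph{Conventions.}
A field is \emph{non-real} if $-1$ is a sum of squares in it. A \emph{henselian $p$-adic field} $k$ is the fraction field of a henselian discrete valuation ring $\sO_k$ of characteristic $0$ with finite residue field of characteristic $p$. The letter $\ell$ denotes a prime, and
\[
Q_q(X/F)=K_q(F)/\bigl(N_q(X/F)+\ell K_q(F)\bigr).
\]
We write $H^n(-)$ for \'etale cohomology with coefficients in $\Z/\ell$. It is used only in the presence of a chosen primitive $\ell$-th root of unity, so we omit Tate twists and identify $K_n(F)/\ell$ with $H^n(F)$. Valuations have arbitrary rank and may be trivial. A \emph{model} of a field $F$ over a subring $R$ is an integral projective $R$-scheme with function field $F$. The set $\RZ(F/R)$ of valuation rings of $F$ containing $R$ is given the constructible topology, for which it is profinite.

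\section{D\'evissage and towers of extensions}\label{sec:towers}

The first lemma is a form of the d\'evissage of \cite{ELW} and \cite[\S2]{Wit}.

\begin{lem}\label{lem:min}
Let $X$ be a proper scheme over a field $K$, and $E$ a coherent sheaf with $\ell\nmid\chi(X,E)$. There is an integral closed subscheme $W\subset X$ such that $\ell\nmid\chi(W',\sO_{W'})$ for every proper birational morphism $W'\to W$ with $W'$ integral. The algebraic closure of $K$ in $K(W)$ has degree prime to $\ell$.
\end{lem}

\begin{proof}
The structure sheaves of the integral closed subschemes generate $G_0(X)$. Take $W$ minimal with $\ell\nmid\chi(W,\sO_W)$. Then $\ell$ divides the Euler characteristic of every sheaf supported on a proper closed subset of $W$, so that $\chi(W',\sO_{W'})\equiv\chi(W,\sO_W)$ modulo $\ell$. If $W'$ is the normalisation, its cohomology groups are vector spaces over the algebraic closure of $K$ in $K(W)$. This gives the last assertion.
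\end{proof}

\begin{prop}\label{prop:red}
Let $F$ be a field of characteristic $0$. Suppose that $Q_q(X/F')=0$ for every prime $\ell$, every finite extension $F'/F$ containing $\mu_\ell$, and every smooth, projective, geometrically connected $F'$-variety $X$ with $\ell\nmid\chi(X,\sO_X)$. Then $F$ is strongly $C_1^q$.
\end{prop}

\begin{proof}
Let $F'/F$ be any finite extension. Norms from extensions of degree prime to $\ell$ are surjective modulo $\ell$. By Lemma \ref{lem:min} and Hironaka's theorem, we therefore have $Q_q(Y/F')=0$ for every proper $F'$-scheme $Y$ with $\ell\nmid\chi(Y,\sO_Y)$. The group $K_q(F')/N_q(Y/F')$ has finite exponent, so it is killed by an integer prime to $\ell$.

By \cite[Proposition 2.1]{Wit}, it is enough to show that $\chi=\chi(X,\sO_X)$ kills $K_q(F')/N_q(X/F')$ when $X$ is smooth and projective. We may assume $\chi\neq0$. Let $m$ be the largest power of $\ell$ dividing $\chi$, and let $Y=\Sym^mX$. The K\"unneth formula gives
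\[
\chi(Y,\sO_Y)=\binom{\chi+m-1}{m}=\frac{\chi}{m}\prod_{i=1}^{m-1}\frac{\chi+i}{i},
\]
which is prime to $\ell$. A point of $Y$ over a field $L$ defines a zero-cycle of degree $m$ on $X_L$, so $mN_q(Y/F')\subset N_q(X/F')$. Hence $m$ kills the $\ell$-primary part of $K_q(F')/N_q(X/F')$.
\end{proof}

In the rest of this section, $k$ is a number field or a countable henselian $p$-adic field, $\mu_\ell\subset k$, and $F$ is a non-real finitely generated extension of $k$ of transcendence degree $d$. Then $\cd_\ell(F)\leq d+2$ (use \cite{Ser} if $k$ has a real place). Fix a non-zero homomorphism $\varphi\colon H^{d+1}(F)\to\Z/\ell$. An algebraic extension of $F$ is \emph{admissible} if $\varphi\circ N_{F'/F}\neq0$ for each of its finite subextensions $F'/F$.

\begin{prop}\label{prop:tower}
There is an admissible extension $M/F$ whose absolute Galois group is a free pro-$\ell$ group. If $k$ is henselian $p$-adic and $\ell=p$, one can also ensure that
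\begin{equation}\label{eq:deep}
M^*=M^{*p}\cdot(1+pR_M),
\end{equation}
where $R_M$ is the integral closure of $\sO_k$ in $M$.
\end{prop}

\begin{proof}
We use the following theorem of Merkurjev and Suslin \cite[Theorem 2.1]{MS}; see also \cite[Theorem 0.1]{WZ}. If $\theta$ is a symbol and $\theta\cup\alpha=0$ in $H^*(F)$, then $\alpha$ is a sum of norms from finite extensions of $F$ that split $\theta$. As $H^{d+3}(F)=0$, every symbol in $H^2(F)$ is split by a finite admissible extension. For \eqref{eq:deep} we need one more step.

\begin{lem}\label{lem:kummer}
Suppose that $k$ is henselian $p$-adic and $\ell=p$. For every $a\in F^*$, there are a finite admissible extension $F'/F$ and an element $b\in1+pR_{F'}$ such that $ab\in F'^{*p}$.
\end{lem}

\begin{proof}
We may assume that $k$ is algebraically closed in $F$. Choose $\alpha$ with $\varphi(\alpha)\neq0$. Choose a smooth affine $k$-variety $U$ with function field $F$ such that $a$ is a unit on $U$ and $\alpha$ comes from $H^{d+1}(U)$. Let $V=H^d(U_{\bar k})$, and let $k_V/k$ be a finite Galois extension over which the Galois action on $V$ is trivial.

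Let $k'/k$ be unramified of degree $m$, where $m$ is prime to $p[k_V:k]$ and $m>\dim H^1(k)+[k_V:k]$. Let $e$ be the absolute ramification index. The integer $i=pe/(p-1)-1$ is prime to $p$ and at least $e$, and no unit of level exactly $i$ is a $p$-th power. So the image of $1+p\sO_{k'}$ in $H^1(k')$ has dimension at least $m$. By the choice of $m$, there is $b\in1+p\sO_{k'}$ whose class $(b)$ has zero corestriction to $k$ and non-zero restriction to $k'k_V$.

By Artin vanishing, $H^{d+2}(U_{k'})=H^2(k',V)$, and $H^{d+1}(U_{k'})$ surjects onto $H^1(k',V)$. Local duality now has two consequences. First, $\cores\colon H^{d+2}(U_{k'})\to H^{d+2}(U)$ is bijective, because $V^\vee$ has the same invariants over $k$ and over $k'$. Second, cup product with $(b)$ maps $H^{d+1}(U_{k'})$ onto $H^{d+2}(U_{k'})$. Indeed, cup product with $(b)$ is injective from $H^0(k',V^\vee)$ to $H^1(k',V^\vee)$, as one sees by restricting to $k'k_V$.

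Choose $\gamma\in H^{d+1}(U_{k'})$ with $\cores((b)\cup\gamma)=-(a)\cup\alpha$, and put
\[
\alpha'=\gamma+m^{-1}\res(\alpha-\cores\gamma).
\]
Then $\cores\alpha'=\alpha$. Since $\cores(b)=0$, the projection formula gives $\cores((ab)\cup\alpha')=0$, whence $(ab)\cup\alpha'=0$. Thus $\alpha'$ is a norm from $F'=Fk'(\sqrt[p]{ab})$, and $F'$ is admissible.
\end{proof}

These two steps can be applied to any finite admissible extension $F'$ in place of $F$. So can a third: given a finite Galois extension $L/F$, pass to the fixed field of an $\ell$-Sylow subgroup of $\Gal(LF'/F')$. Since $\bar F$ is countable, we can build a tower of finite admissible extensions in which every such $L$ is eventually treated, and so is every symbol and every element defined at some stage. The union $M$ has a pro-$\ell$ Galois group and satisfies \eqref{eq:deep} when required. Moreover $H^2(M)=0$, because this group is generated by symbols. Hence the Galois group is free.
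\end{proof}

\section{Henselian fields of cohomological dimension 1}\label{sec:local}

Let $K$ be a henselian valued field of characteristic $0$, with valuation $v$, valuation ring $\sO$, residue field $\kappa$, value group $\Gamma$ and absolute Galois group $G$.

\begin{definition}\label{def:split}
Let $\sZ$ be a smooth $\sO$-scheme with geometrically integral closed fibre. Its local ring at the generic point of that fibre is a valuation ring with value group $\Gamma$. We call its fraction field a \emph{smooth extension} of $K$. A $K$-scheme is \emph{split} if it has a point in a smooth extension of $K$.
\end{definition}

\begin{thm}\label{th:local}
Suppose that $G$ is a free pro-$\ell$ group. Let $X$ be a proper $K$-scheme with $\ell\nmid\chi(X,\sO_X)$.
\begin{enumerate}
\item If $\operatorname{char}\kappa\neq\ell$, then $X$ is split.
\item If $\operatorname{char}\kappa=\ell$, if $\Gamma=\ell\Gamma$, and if every element of $\sO/\ell\sO$ is an $\ell$-th power, then $X(K)\neq\varnothing$.
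\end{enumerate}
\end{thm}

Cases (A) and (B) below are close to \cite[Proposition 7.4]{Wit}, to its extension to tame fields in \cite{GK}, and to \cite[Theorem 3.1]{ELW}. The use of deep ramification in case (C) follows Tate and Coates--Greenberg \cite{CG}.

\begin{proof}
The finite extensions of $\kappa$ have $\ell$-power degree, $\kappa$ is perfect, and $\Gamma$ is a $\Z_{(\ell)}$-module. Consider three cases.
\begin{enumerate}
\item[(A)] $\operatorname{char}\kappa\neq\ell$ and $\Gamma$ is divisible. Then $\bar K/K$ is unramified.
\item[(B)] $\operatorname{char}\kappa\neq\ell$, $\kappa$ is algebraically closed, $G\simeq\Z_\ell$, and no non-zero convex subgroup of $\Gamma$ is divisible.
\item[(C)] The hypotheses of (2) hold and $v$ has rank $1$.
\end{enumerate}
In cases (B) and (C) we shall prove that $X(K)\neq\varnothing$. In case (A) we shall prove that $X$ is split, and that there is a proper $\kappa$-scheme $X_0$ with $\ell\nmid\chi(X_0,\sO_{X_0})$ such that $X_0(\kappa)\neq\varnothing$ implies $X(K)\neq\varnothing$.

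Let us check that this suffices. In (1), suppose that $\Gamma$ is not divisible, and coarsen $v$ by the largest divisible convex subgroup of $\Gamma$. The residue field then has no cyclic extension of degree $\ell$, since one would yield a non-split cyclic algebra over $K$. So it is algebraically closed, $G$ is abelian, and we are in case (B). In (2), coarsen $v$ so that its maximal ideal is $\sqrt{\ell\sO}$. The valuation ring $\sO[1/\ell]$ falls under (A), and its residue field falls under (C).

By Lemma \ref{lem:min} and Chow's lemma, we may assume that $X$ is projective and geometrically integral of positive dimension, and that $\chi(\sO)$ is prime to $\ell$ on every modification of $X$. Spread $X$ out to an integral projective scheme $\sX$ over the spectrum $S$ of a finitely generated subring of $\sO$. By \cite[Theorem 5.9]{dJ}, there are alterations $S_1\to S$ and $\sX_1\to\sX$, and a finite group $G_1$ acting on both, with two properties. The invariants of $G_1$ in their function fields are the function fields of $S$ and $\sX$; and $\sX_1\to S_1$ is a composite of $G_1$-equivariant projective nodal curves.

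Let $\bar\sO$ be the valuation ring of $\bar K$. Choose $s\colon\Spec\bar\sO\to S_1$ over $S$, and set
\[
\widetilde G=\{(\sigma,g)\in G\times G_1: s\circ\sigma=g\circ s\},\qquad
\sY=\sX_1\times_{S_1}\Spec\bar\sO .
\]
The group $\widetilde G$ acts on $\sY$. It is an extension of $G$ by the subgroup $H\subset G_1$ that acts trivially on $S_1$. Let $\sW$ be the closure of the generic fibre in $(\sX_1/H)\times_{S_1}\Spec\bar\sO$. It is flat and projective, its geometric points are the $H$-orbits of those of $\sY$, and its generic fibre comes from a modification of $X$. So its closed fibre $\sW_0$ has $\ell\nmid\chi(\sW_0,\sO_{\sW_0})$. The group $G$ acts semilinearly on $\sW$. Here and below, all actions of $G$ come by base change from a finite Galois extension.

\begin{lem}\label{lem:fixed}
In cases \textup{(B)} and \textup{(C)}, let $G$ act semilinearly on a projective $\bar\kappa$-scheme $Z$ with $\ell\nmid\chi(Z,\sO_Z)$. Then $G$ fixes a point of $Z(\bar\kappa)$.
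\end{lem}

\begin{proof}
In case (B), a cyclic $\ell$-group acts linearly, and the assertion is one of the fixed point theorems of \cite{Hau}. Case (C) is a semilinear variant of another of them, and we give the argument.

Descend to an action of a finite $\ell$-group $\Delta$ on a scheme over a finite extension $\kappa_1$ of $\kappa$. Let $W$ be minimal among the reduced stable closed subschemes that carry an equivariant coherent sheaf with $\ell\nmid\chi$. Its components are permuted transitively. Modulo $\ell$, the Euler characteristic of an equivariant sheaf on $W$ depends only on its stalk at a generic point, viewed as a semilinear representation of the stabiliser. In characteristic $\ell$, such a representation of an $\ell$-group is an iterated extension of trivial ones. Hence $\chi\equiv c\cdot\mathrm{rank}$ for some $c$ prime to $\ell$. Direct image by the absolute Frobenius preserves $\chi$ and multiplies the rank by $\ell^{\dim W}$, so $\dim W=0$. The degree of $W$ over $\kappa_1$ is then a power of $\ell$ congruent to $c$. It is therefore $1$.
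\end{proof}

In cases (B) and (C), put $K'=K$. In case (A), $\sW_0$ descends to a $\kappa$-scheme $X_0$. If $X_0(\kappa)\neq\varnothing$, put $K'=K$ again. Otherwise, Lemma \ref{lem:min} gives a geometrically integral subscheme $W\subset X_0$. As $G$ is projective, there is a perfect algebraic extension $\kappa'$ of $\kappa(W)$ whose absolute Galois group maps isomorphically onto $G$. Let $t$ be a transcendence basis of $\kappa'/\kappa$, and let $p$ be the characteristic exponent of $\kappa$. Henselise $K(t^{1/p^\infty})$ at the Gauss valuation, and let $K'$ be the unramified extension with residue field $\kappa'$. This $K'$ is a filtered union of smooth extensions of $K$.

It remains to show, in all cases, that $X(K')\neq\varnothing$. The field $\Omega=K'\otimes_K\bar K$ is henselian, with divisible value group and algebraically closed residue field $\omega$, and $\Gal(\Omega/K')=G$. By construction or by Lemma \ref{lem:fixed}, $G$ fixes a point of $\sW(\omega)$. Lift it to $y_0\in\sY(\omega)$. The stabiliser of $y_0$ in $\widetilde G$ surjects onto $G$, and this surjection has a section because $G$ is projective. We obtain a semilinear action of $G$ on $\sY$ that fixes $y_0$. It is compatible with the tower of nodal curves and with the map from the generic fibre to $X$. Applying the next lemma at each stage of the tower, we lift $y_0$ to a fixed point of $\sY(\sO_\Omega)$. Its image lies in $X(\Omega)^G=X(K')$.
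\end{proof}

\begin{lem}\label{lem:curve}
Keep the notation of the above proof. Let $G$ act semilinearly on a projective nodal curve $\sC$ over $\sO_\Omega$. Every fixed point $c\in\sC(\omega)$ lifts to a fixed point of $\sC(\sO_\Omega)$.
\end{lem}

\begin{proof}
Suppose first that $c$ is a smooth point. Descend to a finite Galois extension $L/K'$, with group $\Delta$, over which $c$ is rational. The henselian local ring at $c$ is the henselisation of $\sO_L[T]$ at the origin of the closed fibre. In cases (A) and (B) we may average over $\Delta$. We can then choose $T$ invariant in case (A), by Hilbert's Theorem 90 on the cotangent line of the closed fibre, and we can choose it to be an eigenvector in case (B). The section $T=0$ is then fixed.

In case (C), expand $gT=b_g+a_gT+\cdots$ for $g\in\Delta$, and put $r=\max|b_g|<1$. Choose $\varepsilon\in\sO$ with $r<|\varepsilon|^2<1$. The completion of $K$ is perfectoid. By almost purity \cite[Proposition 5.23]{Sch}, there are finitely many $\lambda_i,\mu_i$ in the completion of $\sO_L$ such that $\sum_i\mu_i\,g(\lambda_i)$ equals $\varepsilon$ for $g=1$ and $0$ otherwise. As $a_1=1$, some $\lambda=\lambda_i$ satisfies $|\sum_g g(\lambda)a_g|\geq|\varepsilon|$. By density we may take $\lambda\in\sO_L$. The invariant function $f=\sum_g g(\lambda T)$ satisfies $|f(0)|\leq r<|f'(0)|^2$. By Hensel's lemma it has a unique zero in the disc $|T|<|f'(0)|$. This disc is stable because its radius exceeds $r$, so the zero is fixed.

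Suppose now that $c$ is a node. Its henselian local ring $A$ is the henselisation of $\sO_\Omega[x,y]/(xy-a)$, with $v(a)>0$. If $a=0$, the section $x=y=0$ is the non-smooth locus, and it is fixed. Assume $a\neq0$. For $g\in G$, the function $gx$ is a unit times $x$, or a unit times $y$ if $g$ exchanges the two branches. Indeed, the ratio is invertible on the generic fibre and at both generic points of the closed fibre.

Choose $b\in\Omega$ with $0<v(b)<v(a)$, and with $2v(b)=v(a)$ if some $g$ exchanges the branches. Put $z=x/b$. The ring $A[z,z^{-1}]\subset A\otimes\Omega$ is stable under $G$ and ind-\'etale over $\sO_\Omega[z,z^{-1}]$, with closed fibre $\mathbf G_{\mathrm m,\omega}$. By the smooth case, it suffices to find a fixed point on this fibre.

If some $g$ exchanges the branches, it exchanges $z=0$ and $z=\infty$, so any fixed point of $\bP^1(\omega)$ will do. One exists by Lemma \ref{lem:fixed} in cases (B) and (C). In case (A) it exists because the residue field of $K'$ has trivial Brauer group.

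Otherwise the action is given by a cocycle with values in $\omega^*$, and we need its class to vanish. In case (A), $H^1(G,\omega^*)=0$ by Hilbert's Theorem 90. In case (C), the same holds because $\omega^*$ is uniquely $\ell$-divisible. In case (B), $H^1(G,\omega^*)=(\Gamma\otimes\Q)/\Gamma\simeq\Q_\ell/\Z_\ell$, and the class vanishes when $v(b)$ lies in a certain coset of $\Gamma$. By the hypothesis on convex subgroups, there is a positive $\gamma\in\Gamma\setminus\ell\Gamma$ bounded by a multiple of $v(a)$. Every coset contains arbitrarily small positive rational multiples of $\gamma$, so a suitable $b$ exists.
\end{proof}

\begin{cor}\label{cor:compact}
Let $k$ be a number field or a henselian $p$-adic field, and put $R=k$ or $R=\sO_k$ accordingly. Let $F/k$ be finitely generated, and let $X$ be a proper $F$-scheme with $\ell\nmid\chi(X,\sO_X)$. Let $M/F$ be an algebraic extension with free pro-$\ell$ absolute Galois group.
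\begin{enumerate}
\item If $\ell\in R^*$, there is a finite subextension $F'/F$ of $M$ such that $X$ is split over the henselisation of $F'$ at every point of $\RZ(F'/R)$.
\item If $R=\sO_k$, $\ell=p$ and \eqref{eq:deep} holds, there are a finite subextension $F'/F$ of $M$, a model $B$ of $F'$ over $k$, and an \'etale morphism $Z\to B$ of finite type whose generic fibre maps to $X$, such that $Z(K)\to B(K)$ is onto for every henselian valued extension $K/k$.
\end{enumerate}
\end{cor}

\begin{proof}
The henselisations of $M$ again have free pro-$\ell$ Galois groups. For $v\in\RZ(M/R)$, the ring $\sO_v^h$ is the filtered colimit of the rings $\sO^h_{\sB,b}$. Here $\sB$ runs over the models over $R$ of the finite subextensions, and $b$ is the centre of $v$.

(1) Apply Theorem \ref{th:local}~(1) at $v$ and spread out. We find a model $\sB$, an \'etale morphism $V\to\sB$ with a section over a locally closed subset $C_v$ containing $b$, and a smooth morphism $\sZ\to V$. The fibres of $\sZ$ along the section are geometrically integral, and its generic fibre over $\sB$ maps to $X$. By Hensel's lemma, $X$ is split at every valuation centred in $C_v$, on any extension of the function field of $\sB$. The inverse images of the $C_v$ form an open cover of the compact space $\RZ(M/R)$. Take a finite subcover, and let $F'$ contain the corresponding function fields.

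(2) Consider only the $v$ of residue characteristic $p$, which form a compact set. By \eqref{eq:deep}, the value group of $v$ is $p$-divisible and Frobenius is surjective on $\sO_v/p$. It is then also surjective on the ind-\'etale algebra $\sO_v^h/p$. So Theorem \ref{th:local}~(2) applies, and we may take $\sZ=V$ above. Choose a finite subcover and a model $\sB'$ dominating the corresponding models. Let $V'$ be the disjoint union of the pull-backs of the schemes $V$. Every point of the closed fibre of $\sB'$ lifts to $V'$ with the same residue field. By properness and Hensel's lemma, $Z=V'\otimes k$ and $B=\sB'\otimes k$ have the required property.
\end{proof}

\section{A descent theorem for Kato complexes}\label{sec:kato}

Let $k$ be a field of characteristic $0$ containing $\mu_\ell$, and let $F/k$ be finitely generated of transcendence degree $d$. Let $X$ be a smooth, projective, geometrically connected $F$-variety. It extends to a smooth projective scheme $X_U$ over every small enough smooth affine $k$-variety $U$ with function field $F$. Write $X_U^m$ for the $m$-th fibre power over $U$.

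Let $D$ be a functor to complexes, covariant for proper morphisms and contravariant for open immersions. Denote by $\Sigma_U(D)$ the total complex of
\[
\cdots\longrightarrow D(X_U^3)\longrightarrow D(X_U^2)\longrightarrow D(X_U)\longrightarrow D(U),
\]
where the maps are alternating sums of projections and $D(X_U)$ is in column $0$. Put $\Sigma(D)=\varinjlim_U\Sigma_U(D)$. The first example is the Kato complex $C(Y)$ of a $k$-scheme $Y$. In degree $a$, it is the sum of the groups $H^{a+2}(k(y))$ over the points $y$ of dimension $a$.

\begin{lem}\label{lem:obstruction}
If $\cd_\ell(F)\leq d+2$, then $H_{d+1}(\Sigma(C))\simeq Q_{d+1}(X/F)$.
\end{lem}

\begin{proof}
Let $Y=X^m$ and $e=\dim Y$. Put $h_j(Y)=\varinjlim_UH_{d+j}(C(X_U^m))$, which vanishes for $j<0$. By the bound on cohomological dimension, the coniveau spectral sequence of $Y$ has no row above the one that computes $h_*(Y)$. It gives $h_0(Y)=H^{2e+d+2}(Y)$ and an exact sequence
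\[
\bigoplus_{y\in Y\text{ closed}}H^{d+1}(F(y))\longrightarrow H^{2e+d+1}(Y)\longrightarrow h_1(Y)\longrightarrow0.
\]
Write $H_1(\bar Y)=H^{2e-1}(Y_{\bar F})$. The Hochschild--Serre spectral sequence gives $h_0(Y)=H^{d+2}(F)$ and an exact sequence
\[
H^{d+2}(F,H_1(\bar Y))\longrightarrow H^{2e+d+1}(Y)\longrightarrow H^{d+1}(F)\longrightarrow0 .
\]
Together they yield an exact sequence, covariant in $Y$,
\[
H^{d+2}(F,H_1(\bar Y))\longrightarrow h_1(Y)\longrightarrow Q_{d+1}(Y/F)\longrightarrow0 .
\]
In the spectral sequence of $\Sigma(C)$, the row $h_0$ is exact and $h_j(\Spec F)=0$ for $j>0$. So $H_{d+1}(\Sigma(C))$ is the cokernel of $p_{1*}-p_{2*}\colon h_1(X^2)\to h_1(X)$. Now $p_{1*}-p_{2*}$ is zero on $Q_{d+1}(X^2/F)=Q_{d+1}(X/F)$. It is a split surjection from $H_1(\bar X^2)=H_1(\bar X)^{\oplus2}$ onto $H_1(\bar X)$. The lemma follows.
\end{proof}

From now on we consider two situations. In each, the complex $D(T)$ of an $R$-scheme $T$ of finite type has terms $D_a(T)=\bigoplus_{\delta(t)=a}D(t)$. Here $\delta(t)$ is the dimension of the closure of $t$ in a compactification of $T$ over $R$, and the differential $\partial$ is given by residues.
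\begin{enumerate}
\item[(a)] $k$ is henselian $p$-adic, $\ell\neq p$, $R=\sO_k$, and $D(t)=H^{\delta(t)+1}(\kappa(t))$. On $k$-schemes, $D$ is $C$ shifted by one degree.
\item[(b)] $k$ is a number field, $R=k$, and $D(t)$ is the group of coinvariants of $\Gal(\bar k/k)$ in $H^{\delta(t)}(\kappa(t)\otimes_k\bar k)$.
\end{enumerate}
Put $T^\circ=T\otimes k$ in case (a) and $T^\circ=\varnothing$ in case (b). In both cases $D(t)=\Z/\ell$ when $\delta(t)=0$, and summation defines a degree map. We use the following theorem of Kerz--Saito \cite[Theorem 8.1]{KS} and Jannsen \cite[Theorem 0.7]{Jan}.
\begin{quote}
$(*)$ Let $T$ be regular, connected and projective over $R$. If $T^\circ\neq\varnothing$, then $D(T)$ is acyclic. Otherwise the degree $D(T)\to\Z/\ell$ is a quasi-isomorphism.
\end{quote}

\begin{thm}\label{th:kato}
In situations \textup{(a)} and \textup{(b)}, suppose that $X$ is split over the henselisation of $F$ at every point of $\RZ(F/R)$. Then $\Sigma(D)$ is acyclic.
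\end{thm}

The proof identifies Kato homology with the homology of a space of valuations, in the spirit of the comparisons with dual complexes in \cite{JS,KS}. It then contracts that space using an analogue of the universal points of \cite{Poi}.

\begin{proof}
We show that each $\Sigma_U(D)$ is acyclic. Fix a model $\sB$ of $F$ over $R$ containing $U$. For a finitely generated extension $L/F$, let $T$ run over the models of $L$ over $R$ that dominate $\sB$, and put
\[
\sD(L)=\varinjlim_T\operatorname{Hom}(D(T_U),\Z/\ell).
\]
Let $L_m=F(X^m)$. The natural map from the dual of $D(X_U^m)$ to $\sD(L_m)$ is a quasi-isomorphism. Indeed, by Hironaka's theorem, the sequences of blow-ups of $X_U^m$ with smooth centres are cofinal among the $T_U$. Such a blow-up induces a quasi-isomorphism on $D$, as one checks fibre by fibre. For a projective space over $\kappa(t)$, the projective bundle formula for cycle modules \cite{Rost} gives $D(t)$, together with groups of higher cohomological degree, and these vanish.

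Let $\Ch_j(T)$ be the set of chains $(t_0,\dots,t_j)$ of points of $T$ in which $t_i$ is a specialisation of $t_{i-1}$. For the constructible topology, $\Ch_\bullet(T)$ is a simplicial profinite set. Let $\sA(T)$ be the normalised complex of continuous cochains with values in $\Z/\ell$ that vanish on the chains contained in $T\setminus T_U$ and on those contained in $T^\circ$. Put $\sA(L)=\varinjlim_T\sA(T)$. This is the analogous complex for $\Ch_j(L)=\varprojlim_T\Ch_j(T)$, the space of chains of valuation rings $\sO_0\supset\dots\supset\sO_j\supset R$ of $L$. The theorem follows from the next two lemmas.
\end{proof}

\begin{lem}\label{lem:compare}
There is a quasi-isomorphism $\sA(L)\to\sD(L)$, natural in $L$.
\end{lem}

\begin{proof}
For $c\in D(t)$, define a normalised chain $\rho(c)$ by induction on $\delta(t)$. Put $\rho(c)=c\,[t]$ if $\delta(t)=0$, and $\rho(c)=[t]*\rho(\partial c)$ otherwise, where $*$ is concatenation. Let $\beta=\partial\rho-\rho\partial$. If $\delta(t)=1$, then $\beta(c)=-\deg(\partial c)[t]$, which vanishes by reciprocity unless $t\in T^\circ$. If $\delta(t)>1$, then $\beta(c)=-[t]*\beta(\partial c)$. As $T^\circ$ is open, $\rho$ is a morphism of complexes modulo the chains contained in $T^\circ$. By induction on $\delta(t)$ it commutes with proper direct images; when $\delta(t)$ drops, both sides vanish because the image chains are degenerate. Transposition gives natural maps $\sA(T)\to\operatorname{Hom}(D(T_U),\Z/\ell)$.

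Suppose that $T$ is regular and that $T\setminus T_U$ is a strict normal crossings divisor. Then this map is a quasi-isomorphism. Both sides satisfy localisation, and Mayer--Vietoris for closed covers. So it suffices to compare, for a connected regular closed subscheme $W\subset T$, the dual of $D(W)$ with the cochains of $W$ that vanish on $W^\circ$. Concatenation with the generic point contracts $\Ch_\bullet(W)$, and also $\Ch_\bullet(W^\circ)$ if the latter is non-empty. The comparison is therefore $(*)$.

Let $\widetilde L/L$ be finite Galois with group $\Delta$. Then $\Ch_j(L)=\Ch_j(\widetilde L)/\Delta$, so $\sA(L)=\sA(\widetilde L)^\Delta$. The $\Delta$-equivariant models $\widetilde T$ of $\widetilde L$ are cofinal, and so are their quotients $T$. Moreover $D(T_U)=D(\widetilde T_U)_\Delta$, because in top cohomological degree corestriction identifies the coinvariants with the cohomology of the base. Hence $\sD(L)=\sD(\widetilde L)^\Delta$. Summing over cosets shows that the cohomology of the cone of $\sA(L)\to\sD(L)$ injects into the corresponding cohomology for $L'$, whenever $L'/L$ is finite of degree prime to $\ell$.

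Any class in this cohomology is defined on some model $T$. By Gabber's theorem \cite[Theorem 2.4]{IT} in case (a), and by Hironaka's in case (b), $T$ has a regular projective alteration of degree prime to $\ell$ on which the inverse image of $T\setminus T_U$ is a strict normal crossings divisor. The class dies there, so it is zero.
\end{proof}

\begin{lem}\label{lem:cech}
The sequence $0\to\sA(L_0)\to\sA(L_1)\to\sA(L_2)\to\cdots$ is exact.
\end{lem}

\begin{proof}
Normalisation is exact, so we may work with all continuous functions on $\Ch_j(L_m)$, for a fixed $j$. The vanishing conditions are pulled back from an open and closed subset of $\Ch_j(F)$. Exactness can thus be checked on the fibres over a point of the profinite set $\Ch_j(F)$. Let $v$ be the finest valuation in this chain, and $K$ the henselisation of $F$ at $v$. A valuation of $L_m$ above $v$ has a unique extension to $K(X^m)$ that induces the valuation of $K$. So replacing $F$ by $K$ does not change the fibres.

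There is a smooth extension $K'/K$ containing $K(X)$. If $v$ is trivial, take $K(X)$ itself. Otherwise, start with a point of $X$ over a smooth extension $K''$, and choose \'etale coordinates $x_1,\dots,x_e$ vanishing at it. Let $c\in K^*$ have large valuation. By the implicit function theorem, the equations $x_i=ct_i$ have a solution in the henselisation of $K''(t_1,\dots,t_e)$ for the Gauss valuation. This solution is a generic point of $X$, and it is defined over a smooth extension of $K$.

Let $\sZ$ define $K'$ as in Definition \ref{def:split}. For every valued extension $(L,w)$ of $K$, the local ring of $\sZ\otimes\sO_w$ at the generic point of the closed fibre is a valuation ring with the same value group as $w$. When $L/K$ is finite this ring is $\sO_{K'}\otimes\sO_w$, so $K'/K$ is regular. In general we obtain an extension $w'$ of $w$ to $LK'=\operatorname{Frac}(L\otimes_KK')$. A chain on $L$ with finest member $w$ extends uniquely to a chain on $LK'$ with finest member $w'$.

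This extension of chains is continuous, because its graph is closed. Indeed, $w'$ is characterised by being non-negative on $\sO_{K'}$ and satisfying $w'(\sum\lambda_ie_i)=\min w(\lambda_i)$ whenever $\lambda_i\in L$ and the $e_i\in\sO_{K'}$ have linearly independent residues over the residue field of $K$.

Now restrict from $LK'$ to $L(X)$. Over the chosen point of $\Ch_j(F)$, we obtain a continuous section of $\Ch_j(L(X))\to\Ch_j(L)$ that is natural in $L$. For $L=K(X^m)$, $m\geq0$, these sections form an extra degeneracy, which contracts the complex.
\end{proof}

\section{A descent theorem for locally split \'etale covers}\label{sec:cube}

The following theorem replaces Theorem \ref{th:kato} at the residue characteristic.

\begin{thm}\label{th:cube}
Let $k$ be a henselian $p$-adic field, and $B$ an integral projective $k$-variety of dimension $d$ with function field $F$. Let $Z\to B$ be \'etale of finite type, with generic fibre $Z_\eta$. If $Z(K)\to B(K)$ is onto for every henselian valued extension $K/k$, then $Q_d(Z_\eta/F)=0$ for every prime $\ell$.
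\end{thm}

We first treat one universal symbol, a variable at a time. The inductive step is a form of patching on a curve (compare \cite{HHK,Meh}), combined with the rigidity argument of \cite{SV}.

Put $u(s)=1-1/s$. Fix $r\geq1$ such that the binomial series for $u^{1/\ell}$ converges on $|s|>r$. Let $\bD^n$ be the closed Berkovich polydisc of radius $r$ over the completion of $k$. For $x\in\bD^n$, with completed residue field $\sH(x)$, let $A_x$ be the colimit of the rings of the affine \'etale $\bA^n_k$-schemes endowed with an $\sH(x)$-point above $x$. It is a henselian regular local ring. Its residue field $\kappa_x$ is henselian and dense in $\sH(x)$, hence existentially closed in it.

Call an \'etale morphism $V\to\bA^n_k$ of finite type a \emph{covering} if it has a section over $A_x$ for every $x\in\bD^n$. A section over $A_x$ gives an analytic section near $x$ \cite[Theorem 3.4.1]{Ber93}, so this condition is open in $x$. Recall also that $\bD^n$ is compact.

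\begin{lem}\label{lem:cube}
If $V\to\bA^n_k$ is a covering, the symbol $\{u(s_1),\dots,u(s_n)\}$ vanishes in $Q_n(V_\eta/k(s_1,\dots,s_n))$.
\end{lem}

\begin{proof}
For $n=0$, $V$ has a $k$-point. Let $n\geq1$. We may assume that $V$ is a disjoint union of dense open subsets of hypersurfaces $f_i=0$, where each $f_i\in k[s_1,\dots,s_n][T]$ is monic and irreducible. Take their closures in the total space of $\sO(e)$ over $\bA^{n-1}\times\bP^1$, for large $e$, and form the disjoint union. We get a finite flat morphism $Y\to\bA^{n-1}\times\bP^1$, with $V$ dense and open in $Y$. Let $Y^m$ denote its fibre powers.

After any base change on $\bA^{n-1}$, write $\Pic'(Y^m)$ for the group of line bundles trivialised along the fibre above $s_n=\infty$. Let $\partial\colon\Pic'(Y^2)\to\Pic'(Y)$ be the difference of the two norms. Fix $x\in\bD^{n-1}$. Choose $z_0,z_1\in V(A_x)$ above $s_n=0$ and $s_n=1$, and let $\lambda\in\Pic'(Y_{A_x})$ be the class of $z_1-z_0$. We claim that
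\begin{equation}\label{eq:pic}
\lambda\in\partial\Pic'(Y^2_{A_x})+\ell\Pic'(Y_{A_x}).
\end{equation}

We first prove this over $\sH(x)$. Let $P$ be the Berkovich projective line over $\sH(x)$, and $\bD\subset P$ the closed disc of radius $r$. Let $\sG_m$ be the direct image on $P$ of the sheaf of invertible analytic functions on $Y^m$ that equal $1$ on the fibre at infinity. By GAGA, $H^1(P,\sG_m)=\Pic'(Y^m_{\sH(x)})$. The space $P$ is compact of topological dimension $1$, so $H^1(P,-)$ is right exact (see \cite[\S3.2, \S3.4]{Ber90} for these facts). We must therefore show that $\lambda$ dies in $H^1(P,\sQ)$, where $\sQ=\sG_1/(\partial\sG_2\cdot\sG_1^\ell)$.

Near each point of $\bD$, some open and closed piece of $Y$ maps isomorphically to $P$. Modulo $\partial\sG_2$, a local section of $\sG_1$ equals its norm on this piece and $1$ elsewhere. So the norm $\sQ\to\sG_0/\sG_0^\ell$ is an isomorphism on a neighbourhood of $\bD$. The section $u$ of $\sG_0/\sG_0^\ell$ on $P\setminus\{0,1\}$ is trivial outside $\bD$. Hence it lifts to a section $\tilde u$ of $\sQ$ on $P\setminus\{0,1\}$. On punctured discs around $0$ and $1$, the transition function of $\lambda$ is $u$ on the sheet through $z_0$ or $z_1$, and $1$ on the other sheets. Its image in $\sQ$ is $\tilde u$. Thus $\lambda$ becomes a coboundary, as required.

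The relation descends from $\sH(x)$ to $\kappa_x$, which is existentially closed in it. The restriction $\Pic'(Y^2_{A_x})\to\Pic'(Y^2_{\kappa_x})$ is onto, since line bundles on a proper curve lift over a henselian base \cite[21.9.12]{EGA}, and so do the trivialisations. Let $j$ be the inclusion of the complement of the fibre at infinity. By the Kummer sequence, $\Pic'(Y_{A_x})/\ell$ embeds in $H^2(Y_{A_x},j_!\mu_\ell)$. By proper base change it therefore embeds in $\Pic'(Y_{\kappa_x})/\ell$. This proves \eqref{eq:pic}.

Let $L$ be the fraction field of $A_x$. By \eqref{eq:pic}, there are Cartier divisors $D$ on $Y^2_L$ and $D'$ on $Y_L$, supported away from infinity, and a rational function $y$ on $Y_L$ equal to $1$ at infinity, such that
\[
\operatorname{div}(y)=z_1-z_0-\partial D-\ell D'.
\]
The direct image of $\partial D$ on $\bP^1_L$ is zero. So $u(s_n)/N(y)$ has divisor divisible by $\ell$ and takes the value $1$ at infinity. It is thus an $\ell$-th power, and $u(s_n)$ vanishes in $Q_1(V_\eta/L(s_n))$.

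By compactness of $\bD^{n-1}$, there is a covering $\coprod V_i'\to\bA^{n-1}_k$, with $V'_i$ connected, such that $u(s_n)$ vanishes in $Q_1(V_\eta/k(V_i')(s_n))$ for every $i$. By induction, $\{u(s_1),\dots,u(s_{n-1})\}$ is, modulo $\ell$, a sum of norms from the fields $k(V_i')$. The projection formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cube}]
Let $\Delta^d$ be the algebraic simplex $t_0+\dots+t_d=1$ over $k$, and put $\theta=\{-t_0/t_d,\dots,-t_{d-1}/t_d\}$. We recall three results.
\begin{itemize}
\item Sending a closed point $y$ of $\Delta^d_F$ outside the faces to $N_{F(y)/F}(\theta(y))$ defines an isomorphism $\mathrm{CH}^d(F,d)\to K_d(F)$ \cite[Theorem 4.9]{NS}.
\item For an affine open $U\subset B$, the cycles on $U\times\Delta^\bullet$ whose components are quasi-finite and dominant over $\Delta^\bullet$ compute $\mathrm{CH}^d(U,*)$ \cite[Theorem 2.1]{Sus}.
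\item The complexes of such cycles for $B\setminus U$, $B$ and $U$ form a distinguished triangle \cite[Theorem 5.11]{FV}. In particular, every homology class on $U$ is represented by the restriction of a chain on $B$.
\end{itemize}
It follows that $K_d(F)$ is generated by the elements $N_{k(W)/F}(\theta)$, where $W\subset B\times\Delta^d$ is integral, finite and surjective over $\Delta^d$, and dominant over $B$. It suffices to show that $\theta$ vanishes in $Q_d(Z_\eta/k(W))$ for each such $W$.

Define a birational morphism $\bA^d\to\Delta^d$ by $t_j=s_j\prod_{i>j}(1-s_i)$, where $s_0=1$. Then $u(s_j)=-(t_0+\dots+t_{j-1})/t_j$. Repeated use of the identity $\{a,b\}=\{-a/b,a+b\}$ gives $\theta=\{u(s_1),\dots,u(s_d)\}$.

Let $W'=W\times_{\Delta^d}\bA^d$. For $x\in\bD^d$, the scheme $W'\times_{\bA^d}\Spec A_x$ is a finite sum of henselian local schemes. Their residue fields are finite over $\kappa_x$, so they are henselian valued extensions of $k$. The map from this scheme to $B$ therefore lifts to $Z$. By compactness, there is a covering $V\to\bA^d_k$ such that $W'\times_{\bA^d}V\to B$ lifts to $Z$. Now apply Lemma \ref{lem:cube} and extend scalars to $k(W)$.
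\end{proof}

\section{Function fields over \texorpdfstring{$p$}{p}-adic fields are strongly \texorpdfstring{$C_1^{d+1}$}{C(1,d+1)}}\label{sec:padic}

\begin{thm}\label{th:padic}
Let $k$ be a henselian $p$-adic field, for instance a finite extension of $\Q_p$. Every finitely generated extension $F/k$ of transcendence degree $d$ is strongly $C_1^{d+1}$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:red}, it suffices to show that $Q_{d+1}(X/F)=0$ when $\mu_\ell\subset k$ and $X$ is smooth, projective and geometrically connected with $\ell\nmid\chi(X,\sO_X)$. The variety $X$ and any given symbol are defined over a function field in $d$ variables over a countable subfield that is algebraically closed in $k$. Such a subfield is again henselian $p$-adic. So we may assume that $k$ is countable.

Suppose that $Q_{d+1}(X/F)\neq0$. Choose a non-zero $\varphi\colon H^{d+1}(F)\to\Z/\ell$ that vanishes on $N_{d+1}(X/F)$, and let $M$ be given by Proposition \ref{prop:tower}. For a finite subextension $F'/F$ of $M$, the non-zero character $\varphi\circ N_{F'/F}$ vanishes on $N_{d+1}(X/F')$. Hence
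\begin{equation}\label{eq:survive}
Q_{d+1}(X/F')\neq0.
\end{equation}

If $\ell\neq p$, take $F'$ as in Corollary \ref{cor:compact}~(1). Theorem \ref{th:kato} in situation (a) and Lemma \ref{lem:obstruction} give $Q_{d+1}(X/F')=0$.

If $\ell=p$, take $F'$ and $Z$ as in Corollary \ref{cor:compact}~(2). Since $Z_\eta$ maps to $X$, Theorem \ref{th:cube} gives $Q_d(X/F')=0$. The projection formula then gives $Q_{d+1}(X/F')=0$.

Both conclusions contradict \eqref{eq:survive}.
\end{proof}

\section{Non-real function fields over number fields are strongly \texorpdfstring{$C_1^{d+1}$}{C(1,d+1)}}\label{sec:global}

\begin{thm}\label{th:global}
Every non-real finitely generated extension $F/\Q$ of transcendence degree $d$ is strongly $C_1^{d+1}$.
\end{thm}

For $d=0$, Wittenberg passes from $p$-adic fields to number fields through a local-global theorem of Kato and Saito. Jannsen's Hasse principle plays that role here.

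\begin{proof}
We argue as in \S\ref{sec:padic}. If the theorem fails, Propositions \ref{prop:red} and \ref{prop:tower} and Corollary \ref{cor:compact}~(1) produce, after a finite extension of $F$, the following situation. The field $F$ contains $\mu_\ell$. The variety $X$ is smooth, projective and geometrically connected, with $\ell\nmid\chi(X,\sO_X)$ and $Q_{d+1}(X/F)\neq0$. And $X$ is split over the henselisation of $F$ at every valuation that is trivial on $\Q$.

Let $k$ be the algebraic closure of $\Q$ in $F$. For a place $v$ of $k$, let $k_v$ be the algebraic closure of $k$ in its completion, and let $F_v=F\otimes_kk_v$. Let $D$ be as in situation (b) of \S\ref{sec:kato}. By \cite[Theorem 0.1, Proposition 1.2 and \S4]{Jan}, there is for each $k$-variety $Y$ a natural exact sequence of complexes
\[
0\longrightarrow C(Y)\longrightarrow\bigoplus_vC(Y\otimes_kk_v)\longrightarrow D(Y)\longrightarrow0 .
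\]
Apply it to the $X_U^m$ and pass to the colimit over $U$. By Lemma \ref{lem:obstruction}, we obtain an exact sequence
\[
H_{d+2}(\Sigma(D))\longrightarrow Q_{d+1}(X/F)\longrightarrow\bigoplus_vQ_{d+1}(X/F_v).
\]
The first group vanishes by Theorem \ref{th:kato}. The terms at the finite places vanish by Theorem \ref{th:padic}. At an infinite place, $F_v$ is a non-real field of transcendence degree $d$ over a real closed or algebraically closed field. So $\cd_\ell(F_v)\leq d$ by \cite{Ser}, and $K_{d+1}(F_v)/\ell=0$. Hence $Q_{d+1}(X/F)=0$, a contradiction.
\end{proof}

\section{Consequences and remarks}\label{sec:rem}

In this section $F$ is a field as in Theorem \ref{th:padic} or Theorem \ref{th:global}, so that $\cd(F)=d+2$.

\subsection{The case \texorpdfstring{$i=1$}{i=1} of the conjecture}

\begin{cor}\label{cor:iff}
The field $F$ is $C_1^q$ if and only if $\cd(F)\leq q+1$. In that case $K_q(F)=N_q(X/F)$ for every proper $F$-scheme $X$ with $\chi(X,\sO_X)=\pm1$, for instance for every smooth projective rationally connected variety.
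\end{cor}

\begin{proof}
By the projection formula, the equality $K_q=N_q$ implies $K_{q+1}=N_{q+1}$. It therefore remains to see that $F$ is not $C_1^d$. After a finite extension, $F$ is the function field of a smooth variety with a rational point over a henselian $p$-adic field or a number field $k$. Let $X$ be a conic over $k$ with no rational point. A system of parameters at the point defines an iterated residue $K_d(F)\to\Z$. This map is onto, and it sends $N_d(X/F)$ into $N_0(X/k)=2\Z$.
\end{proof}

The hypothesis that $F$ is non-real cannot be dropped. Over a real field, no symbol $\{-1,\dots,-1\}$ is a sum of norms from the conic $x^2+y^2+z^2=0$.

\subsection{Laurent series}

\begin{cor}
The field $F((t_1))\cdots((t_n))$ is strongly $C_1^{d+n+1}$.
\end{cor}

\begin{proof}
The field $F$ is strongly $C_1^{d+1}$ and has cohomological dimension $d+2$. Apply the transition theorem \cite[Th\'eor\`eme 4.2 and Remarques 4.3]{Wit} $n$ times.
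\end{proof}

In particular, $k((t_1))\cdots((t_n))$ is $C_1^{n+1}$ for every totally imaginary number field $k$. The property $C_{n+1}^{n+1}$ was obtained in \cite[Proposition 6.11]{GS}.

\subsection{The range \texorpdfstring{$q\leq d$}{q at most d}}

Corollary \ref{cor:iff} and the norm residue theorem give every property $C_i^q$ with $q\geq d+1$ that the conjecture predicts for $F$. The remaining predictions are the properties $C_{d+2-q}^q$ for $q\leq d$, and we do not prove them. For $d=0$ they amount to the property $C_2^0$, in particular for totally imaginary number fields. They cannot follow from a condition on Euler characteristics alone, since the conic used in the proof of Corollary \ref{cor:iff} has $\chi(\sO)=1$.

\begin{thebibliography}{HHK09}

\bibitem[Ber90]{Ber90} V. G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

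\bibitem[Ber93]{Ber93} V. G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[CG96]{CG} J. Coates and R. Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).

\bibitem[CTM04]{CTM} J.-L. Colliot-Th\'el\`ene and D. Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[dJ97]{dJ} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES 32 (1967).

\bibitem[ELW15]{ELW} H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristic of coherent sheaves}, J. Algebraic Geom. 24 (2015).

\bibitem[FV00]{FV} E. M. Friedlander and V. Voevodsky, \emph{Bivariant cycle cohomology}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, 2000.

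\bibitem[Gam25]{Gam} F. Gambardella, \emph{Kato--Kuzumaki's properties for function fields over higher local fields}, arXiv:2504.13100.

\bibitem[GK26]{GK} F. Gambardella and K. Kartas, \emph{Transfer principles and the Kato--Kuzumaki conjecture}, arXiv:2603.01815.

\bibitem[GS25]{GS} F. Gambardella and H. C. Shaw, \emph{Stability of the Kato--Kuzumaki's properties under field extensions}, arXiv:2511.05201.

\bibitem[Hau19]{Hau} O. Haution, \emph{Fixed point theorems involving numerical invariants}, Compos. Math. 155 (2019).

\bibitem[HHK09]{HHK} D. Harbater, J. Hartmann and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009).

\bibitem[ILA22]{ILA1} D. Izquierdo and G. Lucchini Arteche, \emph{Homogeneous spaces, algebraic $K$-theory and cohomological dimension of fields}, J. Eur. Math. Soc. 24 (2022).

\bibitem[ILA24]{ILA2} D. Izquierdo and G. Lucchini Arteche, \emph{On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves}, Algebra Number Theory 18 (2024).

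\bibitem[IT14]{IT} L. Illusie and M. Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Ast\'erisque 363--364 (2014).

\bibitem[Izq18]{Izq} D. Izquierdo, \emph{On a conjecture of Kato and Kuzumaki}, Algebra Number Theory 12 (2018).

\bibitem[Jan16]{Jan} U. Jannsen, \emph{Hasse principles for higher-dimensional fields}, Ann. of Math. 183 (2016); numbering as in arXiv:0910.2803.

\bibitem[JS03]{JS} U. Jannsen and S. Saito, \emph{Kato homology of arithmetic schemes and higher class field theory over local fields}, Doc. Math., extra volume (2003).

\bibitem[KK86]{KK} K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory 24 (1986).

\bibitem[KS12]{KS} M. Kerz and S. Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. IH\'ES 115 (2012).

\bibitem[Meh19]{Meh} V. Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. 155 (2019).

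\bibitem[Mer91]{Mer} A. S. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem[MS10]{MS} A. Merkurjev and A. Suslin, \emph{Motivic cohomology of the simplicial motive of a Rost variety}, J. Pure Appl. Algebra 214 (2010).

\bibitem[NS89]{NS} Yu. P. Nesterenko and A. A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).

\bibitem[Poi13]{Poi} J. Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France 141 (2013).

\bibitem[Ros96]{Rost} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).

\bibitem[Sch12]{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Ser65]{Ser} J-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965).

\bibitem[Sus00]{Sus} A. Suslin, \emph{Higher Chow groups and \'etale cohomology}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, 2000.

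\bibitem[SV96]{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

\bibitem[Voe11]{Voe} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem[Wit15]{Wit} O. Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. 164 (2015).

\bibitem[WZ17]{WZ} C. Weibel and I. Zakharevich, \emph{Principal ideals in mod-$\ell$ Milnor $K$-theory}, J. Homotopy Relat. Struct. 12 (2017).

\end{thebibliography}
\end{document}
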